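\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{condition}[thm]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Ho}{H}
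\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\lev}{lev}

\begin{document}

\title{Integral Galois Cohomology of $p$-adic Characters and Hodge--Tate Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by the use of torsion bounds in chromatic homotopy theory and by absolute prismatic cohomology, we prove an exact integral form of Tate's theorem on the Galois cohomology of $\mathbb{C}_p$. For every $p$-adic field $K$ and every continuous character $\psi$, of any weight and conductor, we determine the modules $\Ho^i(G_K,\cO_C(\psi))$. Their torsion is governed by the best approximation to a period of $\psi$, whose accuracy we compute from the Sen weight. In higher rank, we determine the Galois cohomology of every Hodge--Tate crystal on $\cO_K$, and we recover its prismatic cohomology without inverting $p$.
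\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}

\subsubsection{Tate's theorem}

Let $K$ be a complete discretely valued field of characteristic $0$ whose residue field $k$ is perfect of characteristic $p$. Write $G=\Gal(\overline{K}/K)$, let $C$ be the completion of $\overline{K}$, and let $\chi$ be the cyclotomic character. Tate~\cite{Tate} proved that
\begin{equation}\label{eq:tate}
  \Ho^0(G,C)=K \quad\text{and}\quad \Ho^1(G,C)=K\cdot\log\chi\neq0,
\end{equation}
and that both groups vanish after a twist by $\chi^n$ for $n\neq0$. Sen~\cite{Sen80} extended the computation to all semilinear $C$-representations. The vanishing of $\Ho^0$ says that a character has no period in $C$. It does not say how close an element of $C$ can come to being one.

\begin{example}\label{ex:2pii}
Let $K=\QQ_p$ with $p$ odd. An analogue of $2\pi i$ in $C$ would be an element $x\neq0$ with $gx/x=\chi(g)$ for all $g\in G$. There is none, but $x=(-p)^{1/(p-1)}$ satisfies this equation modulo $p$. This produces a nonzero torsion class in $\Ho^1(G,\cO_C(-1))$.
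\end{example}

In general, approximate periods correspond to torsion classes in $\Ho^1$. We are therefore led to the integral form of Tate's problem: determine the $\cO_K$-modules $\Ho^i(G,\cO_C(\psi))$ for all characters $\psi$.

\subsubsection{Bounds on the torsion}

For trivial $\psi$, Sen~\cite{Sen69} computed the cohomology of the ring of integers of a cyclic, totally wildly ramified extension. He also showed that $\Ho^1(G,\cO_{\overline{K}})$ is killed by every element of $\cO_K$ divisible by $p^{1/(p-1)}$. Le Borgne~\cite{LeBorgne} found the optimal constant in the theorem of Ax~\cite{Ax} and described $\Ho^1(G,\cO_{\overline{K}})$ for absolutely unramified $K$.

The twisted groups enter the computation of the rational $K(n)$-local sphere by Barthel, Schlank, Stapleton and Weinstein. They prove that the torsion in $\Ho^*(G,\cO_C)$ is killed by $p^5$, and they bound the torsion for the Tate twists~\cite[Theorem C and \S4]{BSSW}. He~\cite{He} treats general valuation fields up to bounded torsion. To our knowledge, the literature gives only such bounds for the twisted groups.

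\subsubsection{Prismatic cohomology}

A Hodge--Tate crystal on the absolute prismatic site of $\cO_K$ gives rise to a semilinear representation of $G$ over $\cO_C$. By work of Min--Wang~\cite{MinWang}, Gao~\cite{Gao} and Ansch\"utz--Heuer--Le Bras~\cite{AHLB}, the prismatic cohomology of the crystal agrees with the Galois cohomology of this representation once $p$ is inverted. For smooth formal schemes over $\cO_C$, the analogous comparison becomes integral after applying the d\'ecalage functor $L\eta_{\zeta_p-1}$, cf.~\cite[Theorem 8.3]{BMS}. An arithmetic statement of this kind requires the exact torsion.

\subsection{Results}

Fix a uniformiser $\pi\in K$ and normalise the valuation $v$ on $C$ by $v(\pi)=1$. Let $e=v(p)$, and let $\delta$ be the valuation of the different of $K$ over $W(k)[1/p]$. Set
\[
  \ell_0:=\infty,\qquad
  \ell_j:=v(\zeta_{p^j}-1)=\frac{e}{p^{j-1}(p-1)}\quad(j\geq1),\qquad
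  \nu:=\delta+1+\ell_1 .
\]
An \emph{$\cO_C$-representation} is a nonzero finite free $\cO_C$-module $M$ with a continuous semilinear $G$-action. We extend $v$ to $M[1/p]$ by taking the minimum over the coordinates in a basis of $M$.

Suppose that $M$ has rank one; for instance, $M=\cO_C(\psi)$ for a continuous character $\psi\colon G\to\cO_K^\times$. For $0\neq x\in M[1/p]$, the class of $g\mapsto\log(gx/x)$ in $\Ho^1(G,C)$ does not depend on $x$. By~\eqref{eq:tate}, it equals $s\log\chi$ for a unique $s\in K$, the \emph{(Sen) weight} of $M$.

\subsubsection{Approximate periods}

Our first result measures the failure of $M$ to have a period.

\begin{introthm}[Theorem~\ref{thm:rankone}(i)]\label{thm:A}
Let $M$ be an $\cO_C$-representation of rank one and weight $s$. Then
\[
  \sup_{0\neq x\in M[1/p]}\ \inf_{g\in G}\ v\Big(\frac{gx}{x}-1\Big)
  =\ell(s):=\max_{j\geq0}\frac{v(s)+\nu+je}{p^j},
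\]
where $\ell(0)=\infty$. The supremum is attained.
\end{introthm}

Thus the best possible congruence in Example~\ref{ex:2pii} holds modulo $p^{p/(p-1)}$. If $v(s)\geq-\delta-1$, then $\ell(s)=v(s)+\nu$. The terms with $j>0$ account for the large weights. When $k$ is algebraically closed, every $s\in K$ is a weight~\cite{Sen80}.

\subsubsection{Galois cohomology in rank one}

The \emph{level} $\lev(\alpha)$ of $\alpha\in\ZZ[1/p]$ is the least $j\geq0$ with $p^j\alpha\in\ZZ$. Write $\cA:=\ZZ[1/p]\cap[0,1)$. Let $k^{(\kappa)}$ be a $k$-vector space of dimension $\kappa:=\max\{\aleph_0,|k|\}$, and set $\pi^\infty:=0$.

\begin{introthm}[Theorem~\ref{thm:rankone}(ii)]\label{thm:B}
In Theorem~\ref{thm:A}, let $x$ attain the supremum and set $\beta:=v(x)$. Then
\[
  \Ho^1(G,M)\cong k^{(\kappa)}\oplus\bigoplus_{\alpha\in\cA}\cO_K/\pi^{d_\alpha},
  \qquad
  d_\alpha=\big\lfloor\alpha+\beta+\min\{\ell(s),\ell_{\lev(\alpha)}\}\big\rfloor-\lfloor\alpha+\beta\rfloor .
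\]
The module $\Ho^0(G,M)$ is free of rank one if $s=0$ and zero otherwise, and $\Ho^i(G,M)=0$ for $i\geq2$.
\end{introthm}

Only finitely many $d_\alpha$ exceed $1$. The field $K$ enters the exponents only through $p$, $e$ and $\delta$.

\begin{example}\label{ex:twists}
The torsion submodule of $\Ho^1(G,\cO_C)$ is
\[
  \cT:=k^{(\kappa)}\oplus\bigoplus_{0\neq\alpha\in\cA}\cO_K/\pi^{\lfloor\alpha+\ell_{\lev(\alpha)}\rfloor},
\]
which refines the results of Sen and Le Borgne quoted above. For $M=\cO_C(n)$ one may take $\beta=-n\ell_1$, cf. Remark~\ref{rem:twists}. If $n\neq0$, then the largest exponent is
\[
  d_0=v(n)+\delta+1+\lceil n\ell_1\rceil-\lceil(n-1)\ell_1\rceil .
\]
\end{example}

We outline the method. Tate's normalised traces, on which the bounds in~\cite{BSSW} rest, control the cyclotomic tower only up to an error term. Following Le Borgne, we use the Kummer tower of $\pi$. Its monomials $\pi^\alpha$ are orthogonal, and so are their images under $\tau-1$ for a suitable $\tau\in G$. A twist by a character destroys the second property in general. The main new step is to restore it by choosing a generator of $M[1/p]$ which is as close to invariant as possible. Since $C$ is not spherically complete, the existence of such a generator needs a proof; see Proposition~\ref{prop:optimal}.

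\subsubsection{Hodge--Tate crystals}

Let $N\neq0$ be a finite free $\cO_K$-module with an endomorphism $\Theta$. In Definition~\ref{defn:MNA} we attach to it an $\cO_C$-representation $M(N,\pi\Theta)$. Hodge--Tate crystals on $\cO_K$ correspond to those pairs $(N,\Theta)$ which satisfy a certain nilpotence condition. In that case, $M(N,\pi\Theta)$ is the representation given by the crystal, and $\Theta\colon N\to N$ computes its prismatic cohomology, cf.~\cite[\S3]{MinWang} and~\cite[\S\S2--3]{AHLB}.

\begin{introthm}[Theorem~\ref{thm:crystals}]\label{thm:C}
Set $c:=1+\lfloor e/(p-1)\rfloor$ and $M:=M(N,\pi\Theta)$. There are canonical isomorphisms
\[
  \ker\Theta\xrightarrow{\ \cong\ }\Ho^0(G,M)
  \quad\text{and}\quad
  \coker\Theta\xrightarrow{\ \cong\ }\pi^c\Ho^1(G,M).
\]
Moreover, $\Ho^1(G,M)\cong\coker(\pi^c\Theta)\oplus\cT^{\oplus d}$, where $d$ is the rank of $N$, and $\Ho^i(G,M)=0$ for $i\geq2$.
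\end{introthm}

\begin{remark}
By~\cite[Lemma 6.4]{BMS}, Theorem~\ref{thm:C} identifies the prismatic cohomology groups of the crystal with the cohomology groups of $L\eta_{\pi^c}\mathrm{R}\Gamma(G,M)$. The case $\Theta=0$ shows that the canonical map has image $\pi^c\Ho^1(G,M)$ for no other value of $c$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:C} shows that in higher rank the weights alone do not determine the cohomology. For an arbitrary $\cO_C$-representation we prove that $\Ho^1$ is the direct sum of $k^{(\kappa)}$ and a finitely generated module (Theorem~\ref{thm:general}). We do not compute the latter module in that generality.
\end{remark}

\subsection{Notation and conventions}

\subsubsection{Ground fields and rings}

$E$ is the minimal polynomial of $\pi$ over $W(k)$, so that $\delta=v(E'(\pi))$. The ring $\cO_C$ has maximal ideal $\fm$ and residue field $\overline{k}$, which has cardinality $\kappa$. For $r\in\QQ$, we write $\fa_r:=\{x\in C\colon v(x)\geq r\}$; this is an $\cO_C$-representation of rank one. The inertia and wild inertia groups are $I\supseteq P$, and $K^{\mathrm{ur}}$ is the maximal unramified extension. The logarithm $\log\colon C^\times\to C$ is the $G$-equivariant branch which kills $p$ and the Teichm\"uller representatives.

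\subsubsection{Representations}

All cohomology is continuous. $M$ always denotes an $\cO_C$-representation and $W:=M[1/p]$. The valuation $v$ on $W$ is $G$-invariant. For $x\in W$, set
\[
  w(x):=\inf_{g\in G}v(gx-x)\geq v(x).
\]
The \emph{accuracy} of $x\neq0$ is $\acc(x):=w(x)-v(x)\in[0,\infty]$.

\section{Preparations}

This section collects the tools which are common to all of our computations.

\subsection{Generalities on $\cO_C$-representations}

\begin{lem}\label{lem:discrete}
Let $D$ be an $\cO_C$-module which is killed by a power of $\pi$ and carries a semilinear $G$-action with open stabilisers. Then $\Ho^i(G,D)\otimes_{\cO_K}\cO_{K^{\mathrm{ur}}}\cong\Ho^i(I,D)$. Both sides vanish for $i\geq2$.
\end{lem}

\begin{proof}
Each $\Ho^i(I,D)$ is a discrete $\cO_{K^{\mathrm{ur}}}$-module with a semilinear action of $G/I$. By Galois descent along finite unramified extensions, such a module is the base change of its invariants and has no higher cohomology. The Hochschild--Serre spectral sequence gives the first claim. The second holds because $K^{\mathrm{ur}}$ has cohomological dimension one, cf.~\cite[II, \S3.3]{Serre}.
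\end{proof}

\begin{prop}\label{prop:H2}
$\Ho^i(G,M)=0$ for all $i\geq2$.
\end{prop}

\begin{proof}
We have the Milnor sequences
\[
  0\to{\varprojlim_j}^1\,\Ho^{i-1}(G,M/\pi^j)\to\Ho^i(G,M)\to\varprojlim_j\Ho^i(G,M/\pi^j)\to0 .
\]
By Lemma~\ref{lem:discrete}, the groups $\Ho^i(G,M/\pi^j)$ vanish for $i\geq2$, and the transition maps between the $\Ho^1(G,M/\pi^j)$ are surjective. Hence both outer terms vanish for $i\geq2$.
\end{proof}

We use the following result of Sen theory, cf.~\cite{Sen80} and~\cite[\S2]{Fontaine04}:
\begin{equation}\label{eq:sen}
  \dim_K\Ho^1(G,W)=\dim_KW^G<\infty .
\end{equation}

\begin{notation}
$Q(M):=\{x\in W\colon w(x)\geq0\}/(M+W^G)$.
\end{notation}

\begin{lem}\label{lem:torsion}
The map $x\mapsto(g\mapsto gx-x)$ identifies $Q(M)$ with the torsion submodule of $\Ho^1(G,M)$. It is killed by a power of $\pi$, and $\Ho^1(G,M)\cong\cO_K^{\,h}\oplus Q(M)$ with $h=\dim_KW^G$.
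\end{lem}

\begin{proof}
As $G$ is compact, $\Ho^1(G,M)[1/p]=\Ho^1(G,W)$. This gives the first sentence. The cocycles with values in $W$ form a $K$-Banach space $Z$, whose unit ball $Z^\circ$ consists of the cocycles with values in $M$. By~\eqref{eq:sen}, the coboundary map $\partial\colon W\to Z$ has finite dimensional cokernel. The open mapping theorem implies that $\partial W$ is closed and that $\pi^n(Z^\circ\cap\partial W)\subseteq\partial M$ for some $n$. Thus $\pi^nQ(M)=0$. The quotient $\Ho^1(G,M)/Q(M)$ is the image of $Z^\circ$ in the $h$-dimensional normed space $Z/\partial W$. It is bounded and spans this space, so it is free of rank $h$.
\end{proof}

\begin{lem}\label{lem:cardinal}
$\dim_kQ(M)/\pi Q(M)=\kappa$.
\end{lem}

\begin{proof}
The algebraic closure of the field generated by $\pi$ and the Teichm\"uller representatives of $k$ is dense in $C$ and has cardinality $\kappa$. Hence $|Q(M)|\leq|W/M|\leq\kappa$.

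For the lower bound, it suffices by Lemma~\ref{lem:torsion} to find a quotient of $\Ho^1(G,M)$ which is a $k$-vector space of dimension at least $\kappa$. By Proposition~\ref{prop:H2} and Lemma~\ref{lem:discrete}, $\Ho^1(G,M)$ surjects onto $\Ho^1(G,M/\fm M)$, whose dimension is $\dim_{\overline{k}}\Ho^1(I,M/\fm M)$. The $\overline{k}$-linear representation $M/\fm M$ of $I$ has a quotient $\overline{k}(\vartheta)$ for a tame character $\vartheta$, and $\Ho^1(I,-)$ is right exact. It remains to show $\dim_{\overline{k}}\Ho^1(I,\overline{k}(\vartheta))\geq\kappa$.

Choose a finite tame extension $L/K^{\mathrm{ur}}$ which contains $\zeta_p$ and splits $\vartheta$. Its Galois group $\Delta$ is cyclic of order prime to $p$. By Kummer theory, it suffices to check that every character of $\Delta$ occurs in $(L^\times/L^{\times p})\otimes_{\FF_p}\overline{k}$ with multiplicity at least $\kappa$. Let $e_L$ be the absolute ramification index of $L$, and let $\omega$ be the faithful character of $\Delta$ on $\fm_L/\fm_L^2$. The filtration by unit groups shows that $\fm_L^j/\fm_L^{j+1}\cong\overline{k}(\omega^j)$ is a subquotient of $L^\times/L^{\times p}$ whenever $1\leq j\leq e_L$ and $p\nmid j$. Now $\overline{k}(\omega^j)\otimes_{\FF_p}\overline{k}$ contains each $\omega^{jp^i}$ with multiplicity $\kappa$. Every character of $\Delta$ is of this form, because $|\Delta|\leq e_L$.
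\end{proof}

\subsection{The Kummer tower}

\begin{notation}\label{notation:kummer}
Fix compatible systems $(\pi^{1/p^j})_j$ and $(\zeta_{p^j})_j$. They define $\pi^\alpha$ and $\zeta^\alpha$ for all $\alpha\in\ZZ[1/p]$, and $v(\zeta^\alpha-1)=\ell_{\lev(\alpha)}$. Let $H\subseteq G$ be the subgroup fixing all $\pi^\alpha$. By the Ax--Sen--Tate theorem, $F:=C^H$ is the completion of $K(\pi^{1/p^\infty})$. Every $a\in F$ is uniquely a convergent sum
\[
  a=\sum_{\alpha\in\cA}a_\alpha\pi^\alpha\quad\text{with }a_\alpha\in K,
  \qquad\text{and}\qquad v(a)=\min_\alpha\,\big(v(a_\alpha)+\alpha\big).
\]
Define $\gamma\colon G\to\ZZ_p$ by $g\pi^{1/p^j}=\zeta_{p^j}^{\gamma(g)}\pi^{1/p^j}$. The polynomials $X^{p^j}-\pi$ remain irreducible over the maximal tame extension of $K$. We can therefore fix $\tau\in P$ with $\gamma(\tau)=1$, that is $\tau\pi^\alpha=\zeta^\alpha\pi^\alpha$ for all $\alpha$.
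\end{notation}

The field $F$ is perfectoid. Hence, for finite extensions $F''/F'/F$, the trace maps the maximal ideal of $\cO_{F''}$ onto that of $\cO_{F'}$, cf.~\cite[\S6.6]{GabberRamero}. The next lemma is the usual consequence of this fact, which goes back to~\cite[\S3.2]{Tate}.

\begin{lem}\label{lem:descent}
Let $x\in W$ satisfy $v(hx-x)\geq r$ for all $h\in H$. For every $\epsilon>0$, there exists $y\in W^H$ with $v(x-y)\geq r-\epsilon$. Moreover, $W^H\neq0$.
\end{lem}

\begin{proof}
We prove the first assertion for any open subgroup $H'\subseteq H$ in place of $H$. Assume $\epsilon\leq1$. Choose an open subgroup $H''\subseteq H'$ with $v(hx-x)\geq r+1$ for $h\in H''$, and an element $a\in C^{H''}$ with trace $1$ in $C^{H'}$ and $v(a)\geq-\epsilon/2$. Set $x_1:=\sum_hh(ax)$, where $h$ runs through representatives of $H'/H''$. Then
\[
  v(x_1-x)\geq r-\epsilon/2\quad\text{and}\quad v(hx_1-x_1)\geq r+1-\epsilon/2\ \text{ for all }h\in H'.
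\]
Repeating this step with $\epsilon/4,\epsilon/8,\dots$ yields a Cauchy sequence, whose limit is the desired $y$.

Apply this to a basis vector $x$ of $M$ and an open normal subgroup $H'$ which fixes $x$ modulo $\pi$. We get $W^{H'}\neq0$, and finite Galois descent gives $W^H\neq0$.
\end{proof}

\subsection{The class of $\log\chi$ revisited}\label{subsec:z}

We need a representative of $\log\chi$ which vanishes on $H$. The following one comes from Fontaine's computation of the differentials of $\cO_{\overline{K}}$ in~\cite{Fontaine82}, and it appears in this form in~\cite{MinWang}.

Let $\theta\colon A_{\inf}\to\cO_C$ be Fontaine's map, and let $\pi^\flat$ and $\varepsilon$ be the elements of the tilt given by our two compatible systems. The ideal $\ker\theta$ is generated by $E([\pi^\flat])$, and also by $([\varepsilon]-1)/([\varepsilon^{1/p}]-1)$. Denote by $\cE$ and $\mu$ the classes of $E([\pi^\flat])$ and $[\varepsilon]-1$ in the free $\cO_C$-module $\ker\theta/(\ker\theta)^2$. Then $\mu=\lambda\cE$ with $v(\lambda)=\ell_1$. Since $g[\pi^\flat]=[\varepsilon]^{\gamma(g)}[\pi^\flat]$, a first order Taylor expansion gives
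\begin{equation}\label{eq:gE}
  g\mu=\chi(g)\mu\quad\text{and}\quad
  g\cE=\cE+\gamma(g)\pi E'(\pi)\mu=\big(1+\gamma(g)\pi E'(\pi)\lambda\big)\cE .
\end{equation}

\begin{defn}
$z_g:=\log(g\cE/\cE)=\log\big(1+\gamma(g)\pi E'(\pi)\lambda\big)$.
\end{defn}

Thus $z_g=\log\chi(g)-(g-1)\log\lambda$ is a cocycle representing $\log\chi$, and it vanishes on $H$. As $v(\pi E'(\pi)\lambda)=\nu>\ell_1$, we have $v(z_g)\geq\nu$ for all $g$ and $v(z_\tau)=\nu$.

\begin{lem}\label{lem:levels}
For $0\neq\alpha\in\cA$, the number $\alpha+\ell_{\lev(\alpha)}-\ell_1$ lies in $\ZZ[1/p]$ and has level $\lev(\alpha)$. These numbers are pairwise distinct modulo $\ZZ$.
\end{lem}

\begin{proof}
For $j\geq1$, the difference $\ell_1-\ell_j=e(p^{-1}+\dots+p^{-(j-1)})$ has level less than $j$. This gives the first claim. The second follows, because all $\alpha$ of a given level are translated by the same amount.
\end{proof}

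For $t=0$, the following lemma is essentially Le Borgne's computation in~\cite{LeBorgne}.

\begin{lem}\label{lem:orth}
For $t\in K$ and $a\in F$,
\[
  v\big(tz_\tau+(\tau-1)a\big)=\min\Big\{v(t)+\nu,\ \min_{0\neq\alpha\in\cA}\big(v(a_\alpha)+\alpha+\ell_{\lev(\alpha)}\big)\Big\}.
\]
If this number lies in $\ell_1+\ZZ$, then it equals $v(t)+\nu$. If it is finite and $a$ involves only levels at most $m$, then it lies in $\ell_1+p^{-m}\ZZ$.
\end{lem}

\begin{proof}
We have $(\tau-1)a=\sum_{\alpha\neq0}a_\alpha(\zeta^\alpha-1)\pi^\alpha$ and $\nu\in\ell_1+\ZZ$. By Lemma~\ref{lem:levels}, the nonzero terms of $tz_\tau+(\tau-1)a$ have pairwise distinct valuations modulo $\ZZ$. This gives the formula, and the same lemma gives the two remaining claims.
\end{proof}

\begin{cor}\label{cor:tau}
$w(x)=v(\tau x-x)$ for all $x\in W^H$.
\end{cor}

\begin{proof}
The elements $g$ with $v(gx-x)\geq v(\tau x-x)$ form a closed subgroup of $G$ which contains $H$ and $\tau$. Its fixed field lies in $F^{\tau=1}$, which is $K$ by Lemma~\ref{lem:orth}. So this subgroup is $G$.
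\end{proof}

\begin{lem}\label{lem:additive}
Let $b\colon G\to C$ be a cocycle with class $t\log\chi$.
\begin{itemize}
  \item[(i)] If $b$ vanishes on $H$, then $b_\tau=tz_\tau+(\tau-1)a$ for some $a\in F$.
  \item[(ii)] If $b(H)\subseteq\fa_r$ and $r'<r$, then $b_\tau\equiv tz_\tau+(\tau-1)a$ modulo $\fa_{r'}$ for some $a\in F$.
\end{itemize}
\end{lem}

\begin{proof}
Write $b_g=tz_g+(g-1)x$ with $x\in C$. Then $hx-x=b_h$ for $h\in H$. In case (i), $x\in F$. In case (ii), Lemma~\ref{lem:descent} provides $a\in F$ with $v(x-a)\geq r'$.
\end{proof}

\subsection{Adapted bases}

\begin{condition}\label{cond:basis}
Consider a countable family $(x_i)_i$ of nonzero elements of $W^H$.
\begin{itemize}
  \item[(i)] Every $x\in W^H$ is uniquely a convergent sum $\sum_ia_ix_i$ with $a_i\in K$, and $v(x)=\inf_iv(a_ix_i)$.
  \item[(ii)] In this notation, $w(x)=\inf_iw(a_ix_i)$.
  \item[(iii)] $\acc(x_i)\leq1$ for all but finitely many $i$.
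\end{itemize}
\end{condition}

\begin{prop}\label{prop:basis}
If $(x_i)_i$ satisfies Condition~\ref{cond:basis}, then
\[
  \Ho^1(G,M)\cong k^{(\kappa)}\oplus\bigoplus_i\cO_K/\pi^{d_i},\qquad d_i=\lfloor w(x_i)\rfloor-\lfloor v(x_i)\rfloor .
\]
\end{prop}

\begin{proof}
By (ii), the $x_i$ with $w(x_i)=\infty$ form a basis of $W^G$. They account for the free summand in Lemma~\ref{lem:torsion}. Let $S$ be the set of the remaining indices. For $i\in S$, set
\[
  Q_i:=\{a\in K\colon w(ax_i)\geq0\}\big/\{a\in K\colon v(ax_i)\geq0\}\cong\cO_K/\pi^{d_i}.
\]
The assignment $a\mapsto ax_i$ defines a map $Q_i\to Q(M)$. We construct maps $q_i\colon Q(M)\to Q_i$ in the other direction.

Let $x\in W$ with $w(x)\geq0$. For $\epsilon>0$, Lemma~\ref{lem:descent} gives $x_\epsilon=\sum_ia_{i,\epsilon}x_i\in W^H$ with $v(x-x_\epsilon)\geq-\epsilon$. Then $w(x_\epsilon)\geq-\epsilon$. For any second choice with $\epsilon'\leq\epsilon$, (i) and (ii) give
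\begin{equation}\label{eq:eps}
  w(a_{i,\epsilon}x_i)\geq-\epsilon\quad\text{and}\quad v\big((a_{i,\epsilon}-a_{i,\epsilon'})x_i\big)\geq-\epsilon .
\end{equation}
Fix $i\in S$. As $v(K^\times)=\ZZ$, we may replace $-\epsilon$ by $0$ in~\eqref{eq:eps} once $\epsilon$ is small in terms of $i$. For such $\epsilon$, the element $a_{i,\epsilon}$ defines a class $q_i(x)\in Q_i$ which is independent of all choices. The map $q_i$ is $\cO_K$-linear. It vanishes on $M$, where we may take $x_\epsilon=0$, and on $W^G$, where we may take $x_\epsilon=x$.

We claim that $(q_i)_{i\in S}$ is injective on $Q(M)$. Suppose that all $q_i(x)$ vanish, and fix $\epsilon$. Taking $\epsilon'$ small in terms of $i$, we deduce $v(a_{i,\epsilon}x_i)\geq-\epsilon$ from~\eqref{eq:eps} for every $i\in S$. So there exists $u_\epsilon\in W^G$ with $v(x-u_\epsilon)\geq-\epsilon$. The finite values of $v$ on $W^G$ lie in finitely many cosets of $\ZZ$. Hence there is an $\epsilon_0$ with $u_\epsilon-u_{\epsilon_0}\in M$ for all $\epsilon\leq\epsilon_0$. Letting $\epsilon\to0$, we find $x-u_{\epsilon_0}\in M$, which proves the claim.

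The composition $Q_i\to Q(M)\to Q_j$ is the identity if $i=j$ and zero otherwise. By (iii), the set $S_0:=\{i\in S\colon d_i\geq2\}$ is finite. Therefore $Q(M)=\bigoplus_{i\in S_0}Q_i\oplus Q'$, where $Q'$ embeds into $\prod_{i\in S\setminus S_0}Q_i$. In particular, $\pi Q'=0$, and Lemma~\ref{lem:cardinal} gives $Q'\cong k^{(\kappa)}$. Finally, $k^{(\kappa)}\cong k^{(\kappa)}\oplus\bigoplus_{i\in S\setminus S_0}Q_i$ because $S$ is countable.
\end{proof}

\section{Galois cohomology in rank one}

Throughout this section, $M$ has rank one and weight $s$.

\begin{thm}\label{thm:rankone}\hfill
\begin{itemize}
  \item[(i)] The function $\acc$ attains a maximum on $W\setminus\{0\}$, and this maximum is $\ell(s)$.
  \item[(ii)] If $\acc(x)=\ell(s)$ and $\beta=v(x)$, then the modules $\Ho^i(G,M)$ are as in Theorem~\ref{thm:B}.
\end{itemize}
\end{thm}

\subsection{Overview of the proof of Theorem~\ref{thm:rankone}}

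By Lemma~\ref{lem:descent}, $W^H$ is a line over $F$. For $0\neq y\in W^H$, write $\psi_y(g):=gy/y$ and $\xi_y:=\psi_y(\tau)$. The cocycle $\psi_y\colon G\to\cO_C^\times$ is trivial on $H$. Modulo $\fm$, it restricts to a continuous homomorphism from the pro-$p$ group $P$ to $\overline{k}^\times$, which must be trivial. Corollary~\ref{cor:tau} thus gives
\[
  \acc(y)=\inf_{g\in G}v(\psi_y(g)-1)=v(\xi_y-1)>0 .
\]
Set $\ell:=\sup\{\acc(y)\colon0\neq y\in W^H\}$, and let $m\geq0$ be the integer with $\ell_{m+1}<\ell\leq\ell_m$.

In \S\ref{subsec:optimal}, we show that this supremum is attained. In \S\ref{subsec:value}, we prove $\ell=\ell(s)$. In \S\ref{subsec:proof}, we check that the multiples $\pi^\alpha y$ of an element of maximal accuracy satisfy Condition~\ref{cond:basis}.

\subsection{Existence of a best approximate period}\label{subsec:optimal}

The cocycle $\log\psi_y$ vanishes on $H$ and has class $s\log\chi$. By Lemma~\ref{lem:additive}(i),
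\begin{equation}\label{eq:logxi}
  \log\xi_y=sz_\tau+(\tau-1)a\quad\text{for some }a\in F .
\end{equation}

\begin{lem}\label{lem:weightzero}
If $s=0$, then $W^G\neq0$. If $s\neq0$, then $\ell<\infty$.
\end{lem}

\begin{proof}
Let $s=0$ and $0\neq y\in W^H$. Then $\log\psi_y(g)=(g-1)a$ for some $a\in C$. The logarithm $1+\fm\to C$ is surjective with kernel $\mu_{p^\infty}$, so we may write $a=\log u$ with $u\in1+\fm$. The cocycle $g\mapsto g(y/u)/(y/u)$ takes values in the discrete group $\mu_{p^\infty}\subseteq\overline{K}^\times$. It is a coboundary by Hilbert's Theorem 90, hence $W^G\neq0$.

Let $s\neq0$. If $\acc(y)>\ell_1$, then $\acc(y)=v(\log\xi_y)\leq v(s)+\nu$, by~\eqref{eq:logxi} and Lemma~\ref{lem:orth}.
\end{proof}

\begin{prop}\label{prop:optimal}
Let $s\neq0$. There exists $0\neq y\in W^H$ with $\acc(y)=\ell$, and $\ell\in\ell_1+p^{-m}\ZZ$.
\end{prop}

\begin{proof}
Choose $0\neq y\in W^H$ such that $r:=\acc(y)$ is so close to $\ell$ that
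\begin{equation}\label{eq:close}
  r':=2r-\ell_{m+1}>\ell\qquad\text{and}\qquad[r,\ell)\cap(\ell_1+p^{-m}\ZZ)=\emptyset .
\end{equation}
In particular, $\ell_{m+1}<r<r'<2r$.

\emph{Step 1: linearisation.} The map $g\mapsto\psi_y(g)-1$ is an additive cocycle with values in $\fa_r/\fa_{2r}$. As $\Ho^2(G,\fa_{2r})=0$ by Proposition~\ref{prop:H2}, it lifts to a cocycle $b\colon G\to\fa_r$. We have $b(H)\subseteq\fa_{2r}$. Lemma~\ref{lem:additive}(ii) yields $t\in K$ and $a\in F$ with
\[
  \xi_y-1\equiv tz_\tau+(\tau-1)a\pmod{\fa_{r'}}.
\]
Write $a=a'+a''$, where $a'$ collects the terms of level at most $m$ and $a''$ the others. The right-hand side has valuation $r$. By Lemma~\ref{lem:orth},
\[
  v\big(tz_\tau+(\tau-1)a'\big)\geq r,\qquad v\big((\tau-1)a''\big)\geq r,\qquad v(a'')\geq r-\ell_{m+1}>0 .
\]

\emph{Step 2: removing the high levels.} Set $y':=(1-a'')y\in W^H$. Then
\[
  \xi_{y'}=\xi_y-\frac{\xi_y}{1-a''}\,(\tau-1)a''.
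\]
The factor $\xi_y/(1-a'')$ is congruent to $1$ modulo $\fa_{r-\ell_{m+1}}$. Therefore
\begin{equation}\label{eq:improved}
  \xi_{y'}-1\equiv tz_\tau+(\tau-1)a'\pmod{\fa_{r'}}.
\end{equation}
Since $\acc(y')\leq\ell<r'$, both sides of~\eqref{eq:improved} have valuation $\acc(y')$. Step 1 and Lemma~\ref{lem:orth} show that this number lies in $[r,\ell]\cap(\ell_1+p^{-m}\ZZ)$. By~\eqref{eq:close}, it equals $\ell$.
\end{proof}

\subsection{The accuracy in terms of the weight}\label{subsec:value}

From now on, fix $0\neq y\in W^H$ with $\acc(y)=\ell$ and write $\xi:=\xi_y$. Such an element exists by Lemma~\ref{lem:weightzero} and Proposition~\ref{prop:optimal}.

\begin{lem}\label{lem:roots}
For all $\alpha\in\ZZ[1/p]$, $\acc(\pi^\alpha y)=v(\zeta^\alpha\xi-1)=\min\{\ell,\ell_{\lev(\alpha)}\}$.
\end{lem}

\begin{proof}
The first equality holds because $\xi_{\pi^\alpha y}=\zeta^\alpha\xi$. For the second, write $\zeta^\alpha\xi-1=\zeta^\alpha(\xi-1)+(\zeta^\alpha-1)$. This gives the inequality $\geq$, and it gives equality unless $\ell=\ell_{\lev(\alpha)}$. In the latter case, equality follows from the maximality of $\ell$.
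\end{proof}

\begin{prop}\label{prop:value}
$\ell=\ell(s)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:weightzero}, we may assume $s\neq0$. For $n\geq m$,
\[
  v(\xi^{p^n}-1)=\sum_{\zeta\in\mu_{p^n}}v(\zeta\xi-1)
  \stackrel{\text{\ref{lem:roots}}}{=}p^m\ell+\sum_{j=m+1}^np^{j-1}(p-1)\ell_j=p^m\ell+(n-m)e .
\]
For large $n$ this exceeds $\ell_1$, so it equals $v(\log\xi^{p^n})=ne+v(\log\xi)$. Thus $v(\log\xi)=p^m\ell-me$. By Proposition~\ref{prop:optimal}, this number lies in $p^m\ell_1+\ZZ=\ell_1+\ZZ$. Now~\eqref{eq:logxi} and Lemma~\ref{lem:orth} imply
\[
  v(s)+\nu=p^m\ell-me .
\]
The sequence $f(j):=p^j\ell-je$ satisfies $f(j+1)-f(j)=p^j(p-1)(\ell-\ell_{j+1})$, so it is minimal at $j=m$. That is, $\ell\geq p^{-j}(v(s)+\nu+je)$ for all $j\geq0$, with equality for $j=m$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rankone}}\label{subsec:proof}

\begin{lem}\label{lem:adapted}
The family $(\pi^\alpha y)_{\alpha\in\cA}$ satisfies Condition~\ref{cond:basis}.
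\end{lem}

\begin{proof}
Condition~\ref{cond:basis}(i) follows from Notation~\ref{notation:kummer}, and (iii) follows from Lemma~\ref{lem:roots}. For (ii), we apply Corollary~\ref{cor:tau} to
\[
  (\tau-1)\sum_\alpha a_\alpha\pi^\alpha y=\sum_\alpha a_\alpha(\zeta^\alpha\xi-1)\pi^\alpha y .
\]
It suffices to show that the finite numbers among the $\alpha+\min\{\ell,\ell_{\lev(\alpha)}\}-\ell_1$ are pairwise distinct modulo $\ZZ$. Those with $\lev(\alpha)>m$ are pairwise distinct and have level greater than $m$, by Lemma~\ref{lem:levels}. The others equal $\alpha+\ell-\ell_1$. If they are finite, then they are pairwise distinct, and they have level at most $m$ by Proposition~\ref{prop:optimal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rankone}]
(i) Let $0\neq x\in W$ and $0<r<\acc(x)$. Lemma~\ref{lem:descent} gives $x'\in W^H$ with $v(x-x')\geq v(x)+r$. Hence
\begin{equation}\label{eq:approx}
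  v(x')=v(x)\quad\text{and}\quad\acc(x')\geq r .
\end{equation}
This shows $\acc(x)\leq\ell$. As $\acc(y)=\ell=\ell(s)$, (i) follows.

(ii) The claims in degrees $i\neq1$ follow from Lemma~\ref{lem:weightzero} and Proposition~\ref{prop:H2}. In degree one, we first check that $y$ can be chosen with $v(y)=\beta$. If $s=0$, then $x\in W^G$ and we take $y=x$. Otherwise, choose $x'$ as in~\eqref{eq:approx} with $\ell_{m+1}<r<\ell$. Let $a_\alpha\pi^\alpha y$ be the term of $x'$ of valuation $\beta$. By Lemma~\ref{lem:adapted}, its accuracy is at least $\acc(x')>\ell_{m+1}$, so it equals $\ell$ by Lemma~\ref{lem:roots}. We replace $y$ by this term.

Now $v(\pi^\alpha y)=\alpha+\beta$ and $w(\pi^\alpha y)=\alpha+\beta+\min\{\ell(s),\ell_{\lev(\alpha)}\}$. Lemma~\ref{lem:adapted} and Proposition~\ref{prop:basis} give the description of $\Ho^1(G,M)$.
\end{proof}

\subsection{Consequences}

\begin{remark}\label{rem:twists}
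Identify $\cO_C(n)$ with $\cO_C\mu^{\otimes n}$, in the notation of \S\ref{subsec:z}. The element $\cE^{\otimes n}=\lambda^{-n}\mu^{\otimes n}$ has valuation $-n\ell_1$. By~\eqref{eq:gE}, its accuracy is $v(n)+\nu=\ell(n)$. This justifies Example~\ref{ex:twists}; note that $d_\alpha\leq\lceil\ell_1\rceil\leq d_0$ for $\alpha\neq0$.
\end{remark}

\begin{cor}\label{cor:ranktwo}
Let $M'$ be an $\cO_C$-representation such that $M'[1/p]=W_1\oplus W_2$ for $G$-stable lines $W_1$ and $W_2$ of weights $s_1\neq s_2$. Then $M'/\big((M'\cap W_1)\oplus(M'\cap W_2)\big)$ is killed by $\fa_{\ell(s_1-s_2)}$.
\end{cor}

\begin{proof}
$M'$ has a basis $f_1$, $f_2+xf_1$ with $f_i\in W_i$ and $x\in C$. The quotient in question is $\cO_C/\{a\in\cO_C\colon ax\in\cO_C\}$. Write $gf_i=\psi_i(g)f_i$ with $\psi_i(g)\in\cO_C^\times$. As $M'$ is $G$-stable, $\psi_1(g)\psi_2(g)^{-1}gx-x\in\cO_C$ for all $g$. Theorem~\ref{thm:rankone}(i) gives $v(x)\geq-\ell(s_1-s_2)$.
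\end{proof}

\begin{example}
The Hodge--Tate decomposition of the Tate module of an elliptic curve over $K$ thus has denominators of valuation at most $\nu$, whatever the reduction type. This is sharp for every $K$. Indeed, the Tate module of the Tate curve with parameter $\pi$ has a basis $\mu,f$ with $gf=f+\gamma(g)\mu$. By~\eqref{eq:gE}, the element $f-\mu/(\pi E'(\pi)\lambda)$ is invariant.
\end{example}

\section{Galois cohomology in higher rank}

\subsection{Hodge--Tate crystals}

Set $t_g:=z_g/(\pi E'(\pi))$. This is a cocycle which vanishes on $H$, with $v(t_g)\geq\ell_1$ for all $g$ and $v(t_\tau)=\ell_1$. Recall that $v(j!)\leq(j-1)\ell_1$ for $j\geq1$.

\begin{defn}\label{defn:MNA}
Let $N$ be a free $\cO_K$-module of finite rank $d\geq1$ with a topologically nilpotent endomorphism $A$. Then $M(N,A)$ is the module $\cO_C\otimes_{\cO_K}N$ with the action
\[
  g(x\otimes n):=g(x)\exp(t_gA)\,n .
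\]
\end{defn}

The series converges uniformly in $g$, because $t_g^j/j!\in\cO_C$ and $A^j\to0$. It defines an action since $t$ is a cocycle. For $n\in N_K:=N[1/p]$, set
\[
  b_g(n):=\sum_{j\geq1}\frac{t_g^j}{j!}A^{j-1}n .
\]
If $n\in N$, extend $A$ to $N\oplus\cO_Kf$ by $Af=n$. Then $b_g(n)=gf-f$. So $b(n)$ is a cocycle, and by linearity this holds for all $n\in N_K$. It vanishes on $H$, and
\begin{equation}\label{eq:b}
  v(b_g(n))\geq v(n)+\ell_1,\qquad b_g(An)=gn-n .
\end{equation}
Suppose that $A=\pi\Theta$. The \emph{canonical map} $\coker\Theta\to\Ho^1(G,M(N,A))$ sends $n$ to the class of the extension given by $\Theta f=n$. This is the class of $b(\pi n)$.

\begin{thm}\label{thm:crystals}
Let $M=M(N,A)$ and $c=1+\lfloor\ell_1\rfloor$.
\begin{itemize}
  \item[(i)] $\Ho^0(G,M)=\ker A$, $\Ho^1(G,M)\cong\coker(\pi^{c-1}A)\oplus\cT^{\oplus d}$, and $\Ho^i(G,M)=0$ for $i\geq2$.
  \item[(ii)] If $A=\pi\Theta$ for an endomorphism $\Theta$ of $N$, then the canonical map $\coker\Theta\to\Ho^1(G,M)$ is injective with image $\pi^c\Ho^1(G,M)$.
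\end{itemize}
\end{thm}

The proof rests on a variant of Lemma~\ref{lem:orth}. We have $W^H=F\otimes_KN_K=N_K\oplus V$, where $V$ is the space of convergent sums $\sum_{0\neq\alpha\in\cA}\pi^\alpha n_\alpha$ with $n_\alpha\in N_K$.

\begin{lem}\label{lem:orthN}
For $n\in N_K$ and $x'=\sum_{\alpha\neq0}\pi^\alpha n_\alpha\in V$,
\[
  v\big(b_\tau(n)+(\tau-1)x'\big)=\min\Big\{v(n)+\ell_1,\ \min_{0\neq\alpha\in\cA}\big(v(n_\alpha)+\alpha+\ell_{\lev(\alpha)}\big)\Big\}.
\]
\end{lem}

\begin{proof}
Every power series in $A$ with coefficients in $\cO_C$ and constant term $1$ is an automorphism of the module $M$, hence an isometry of $W$. We have $b_\tau(n)=t_\tau Un$ for such a series $U$. Consequently,
\[
  (\tau-1)(\pi^\alpha n_\alpha)=\pi^\alpha(\zeta^\alpha-1)\Big(1+\frac{\zeta^\alpha t_\tau}{\zeta^\alpha-1}\,UA\Big)n_\alpha .
\]
The operator in brackets is again such a series, since $v(t_\tau)=\ell_1\geq v(\zeta^\alpha-1)$. So the individual terms have the stated valuations. As $v(N_K\setminus\{0\})=\ZZ$, Lemma~\ref{lem:levels} shows that the finite ones are pairwise distinct.
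\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crystals}]
(i) Choose bases $(n_j)_j$ and $(n_j')_j$ of $N$ such that $An_j=\pi^{a_j}n_j'$ with $0\leq a_j\leq\infty$. By Corollary~\ref{cor:tau},~\eqref{eq:b} and Lemma~\ref{lem:orthN}, the family $(\pi^\alpha n_j)_{\alpha\in\cA,\,1\leq j\leq d}$ satisfies Condition~\ref{cond:basis}, with
\[
  v(\pi^\alpha n_j)=\alpha,\qquad w(n_j)=a_j+\ell_1,\qquad w(\pi^\alpha n_j)=\alpha+\ell_{\lev(\alpha)}\quad(\alpha\neq0).
\]
This gives $\Ho^0(G,M)=\ker A$. The other claims follow from Propositions~\ref{prop:basis} and~\ref{prop:H2}.

(ii) \emph{Step 1: injectivity.} Let $n\in N_K$ and $x\in W$ satisfy $b_g(n)=gx-x$ for all $g$. Then $x\in W^H$, so $x=n_0+x'$ with $n_0\in N_K$, $x'\in V$ and $v(n_0)\geq v(x)$. By~\eqref{eq:b}, $b_\tau(An_0-n)+(\tau-1)x'=0$. Lemma~\ref{lem:orthN} gives $n=An_0$.

If $x\in M$, then $n_0\in N$. Applying this to $\pi n$ in place of $n$ shows that the canonical map is injective. We also find that $b\colon N_K/AN_K\to\Ho^1(G,W)$ is injective. It is bijective by (i) and~\eqref{eq:sen}.

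\emph{Step 2: the image.} By~\eqref{eq:b}, the cocycle $b(n)$ takes values in $M$ for $n\in\pi^{1-c}N$. Let $B\subseteq\Ho^1(G,M)$ be the submodule formed by the classes of these cocycles. The image of the canonical map is $\pi^cB$. It thus suffices to show that every class lies in $B$, up to a class killed by $\pi^c$.

By Step 1, a cocycle with values in $M$ has the form $g\mapsto b_g(n)+(g-1)x$ with $n\in N_K$ and $x\in W$. Restricting to $H$, we get $v(hx-x)\geq0$ for all $h\in H$. Fix $0<\epsilon<c-\ell_1$. Lemma~\ref{lem:descent} provides $n_0\in N_K$ and $x'\in V$ with $v(x-n_0-x')\geq-\epsilon$. Replacing $(n,x)$ by $(n+An_0,x-n_0)$ does not change the cocycle, so we may assume $n_0=0$. Then
\[
  v\big(b_\tau(n)+(\tau-1)x'\big)\geq-\epsilon .
\]
Lemma~\ref{lem:orthN} implies that both $v(n)$ and $v(x')$ are at least $-\ell_1-\epsilon>-c$. Hence $n\in\pi^{1-c}N$ and $v(x)>-c$. So the class of $b(n)$ lies in $B$, and the class of $g\mapsto(g-1)x$ is killed by $\pi^c$.
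\end{proof}

\subsection{Arbitrary representations}

\begin{thm}\label{thm:general}
For every $\cO_C$-representation $M$, the module $\Ho^1(G,M)$ is the direct sum of $k^{(\kappa)}$ and a finitely generated $\cO_K$-module, and $\Ho^i(G,M)=0$ for $i\geq2$.
\end{thm}

\begin{proof}
The vanishing is Proposition~\ref{prop:H2}. By Lemma~\ref{lem:torsion}, $Q(M)$ is killed by some $\pi^n$. It is therefore a quotient of $(M/\pi^n)^G$. Choose a finite extension $L/K$ whose absolute Galois group $G_L$ fixes a basis of $M/\pi^n$. Then $(M/\pi^n)^G$ embeds into a finite direct sum of copies of $X:=(\cO_C/\pi^n)^{G_L}$. This module fits into the exact sequence
\[
  0\to\cO_L/\pi^n\to X\to\Ho^1(G_L,\cO_C)[\pi^n]\to0 .
\]
Theorem~\ref{thm:rankone}, applied over $L$, shows that $\pi X$ has finite length. Hence so does $\pi Q(M)$. As $Q(M)$ has bounded exponent, it is a direct sum of cyclic modules, and all but finitely many of them are isomorphic to $k$. Lemmata~\ref{lem:torsion} and~\ref{lem:cardinal} complete the proof.
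\end{proof}

\end{document}
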